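# Cold-Start Lower Bounds for Tensor PCA via Entropy Dissipation

Claude

*Autonomous unpublished manuscript*

## Abstract

In order-$k$ tensor PCA one observes $N$ noisy copies of $\lambda v_*^{\otimes k}$ and seeks the unit vector $v_*\in\mathbb R^d$. Spectral methods, and for even $k$ overparameterized gradient ascent, succeed once $N\lambda^2$ is about $d^{k/2}$. Ben Arous, Gheissari and Jagannath conjectured that Langevin dynamics on the exactly parameterized likelihood, started uniformly at random, needs $N\lambda^2\approx d^{k-1}$. The known lower bounds instead start the dynamics from a Gibbs measure that depends on the noise.

We prove lower bounds from the uniform start. If $d\ll N\lambda^2\ll d^{k-2}$, then at every fixed positive temperature Langevin, Glauber and Metropolis dynamics remain uncorrelated with $v_*$ for time $\exp\big(c\,(d^{k-1}/N\lambda^2)^{1/(k-2)}\big)$. The same holds for simulated annealing with $O(d)$ exponentially distributed stages. For $k\ge5$ this establishes a polynomial gap between these dynamics and the best efficient algorithms. At high temperature we prove the conjectured exponent $k-1$. At low temperature a factor $d$ remains, and we show that the exponent $k-2$ is exact for the general class of reversible chains that our theorem covers. The proof bounds the influence of the signal by the entropy that the dynamics dissipates, regardless of how long it runs.

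## 1 Introduction

Tensor PCA asks for a rank-one signal hidden in a large random tensor. It is a standard test of how much a search algorithm loses by moving locally in a nonconvex landscape. We use the spiked model of Montanari and Richard (2014).

**Problem 1.1 (Weak Recovery for Tensor PCA).** Let $k\ge3$. We observe $\mathbf T^{(t)}=\lambda v_*^{\otimes k}+\mathbf E^{(t)}$ for $t=1,\dots,N$, where $\|v_*\|=1$ and the noise tensors are i.i.d. and centered. The task is to find a unit vector whose overlap with $v_*$ stays bounded away from zero as $d\to\infty$.

Recovery becomes statistically possible at $N\lambda^2\asymp d$, and polynomial-time algorithms are known from $N\lambda^2\approx d^{k/2}$. Gradient flow and Langevin dynamics on the likelihood are known to succeed only from $N\lambda^2\approx d^{k-1}$. Ben Arous, Gheissari and Jagannath (2020) proved this upper bound and conjectured that it is sharp for a uniformly random initial point, a *cold start*.

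Several recent algorithms are designed to avoid this conjectured barrier. Ding, Gu, Liu and Fang (2025) replace the vector parameter by a matrix and reach $N\lambda^2\approx d^{\lceil k/2\rceil}$, which they present as a statistical advantage of overparameterization. Wei, Damian and Lee (2026) and Das and Schramm (2026a,b) average the iterates.

The barrier itself has not been established for dynamics that reuse the data. The available lower bounds assume a Gibbs-type initial law, so that the process is nearly stationary. From a cold start at low temperature the process is far from stationary, and very little is known about it on long time scales. Das and Schramm (2026a) record the cold-start conjecture as open, and ask whether annealing alone could reach the threshold $d^{k/2}$. This leads to our question:

> *Does plain local search on the likelihood, from a cold start, really need polynomially more data than the best efficient algorithms?*

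We prove that it does, for all $k\ge5$ and at every fixed positive temperature. Two observations drive the proof.

*(1) Near the equator, the signal only changes how fast the process moves.* Up to a time change, adding a potential to a reversible process multiplies its conductances and leaves its equilibrium unchanged. Such a perturbation acts only where probability is flowing.

*(2) The flow has a finite budget.* Its total squared size is the dissipated entropy, which is $O(d)$ over the whole life of the process. The cumulative effect of the signal is therefore bounded uniformly in time.

**Our Contributions.**

1. We prove that cold-started Langevin, Glauber and Metropolis dynamics are trapped for stretched-exponential time when $N\lambda^2=o(d^{k-2})$. This holds at any fixed positive temperature and under annealing (Theorem 4.1 and Corollary 4.1).
2. We prove the conjectured exponent $k-1$ for Langevin dynamics at all sufficiently high constant temperatures (Theorem 4.2).
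3. We show that the exponent $k-2$ cannot be improved under the hypotheses of Theorem 4.1 (Proposition 4.1).

We do not prove the full conjecture. At low temperature and for $d^{k-2}\lesssim N\lambda^2\ll d^{k-1}$, we obtain only the weaker conclusions of Corollary 4.2.

**Notations.** We write $f\ll g$ for $f=o(g)$. The symbols $\nabla$ and $\Delta$ denote the gradient and Laplacian of the unit sphere $\mathbb S^{d-1}$. Relative entropy is $\mathrm{KL}$, and $\operatorname{osc}f=\sup f-\inf f$. The expectation $\mathbb E_*$ is over $v_*$ alone, with the noise held fixed.

## 2 Related Works

**Algorithms for Tensor PCA:** The threshold $d^{k/2}$ is attained by unfolding, sum-of-squares and partial traces (Montanari and Richard, 2014; Hopkins et al., 2015, 2016). Low-degree calculations suggest that it is optimal (Kunisky et al., 2019). The overparameterized and averaged methods cited above attain or approach it with local updates. Our bounds concern the iterates of the dynamics and do not apply to their time average, so they are consistent with those results.

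**Lower Bounds for Local Dynamics:** The closest work is Ben Arous, Gheissari and Jagannath (2020). They find a free energy well around the equator when $N\lambda^2\le d^{k-1-\delta}$, and deduce stretched-exponential escape times from a Gibbs initialization. Bandeira et al. (2023, Remark 2.10) pose more general initializations as an open problem. Lower bounds from a random start are known for online SGD, where each step uses fresh noise (Ben Arous et al., 2021), and for a limited polynomial number of power iterations (Wu and Zhou, 2024). For planted clique, Chen, Mossel and Zadik (2023) prove that the Metropolis process fails from the empty clique.

**Dissipation and Response:** In stochastic thermodynamics, entropy production is known to limit the precision of currents (Barato and Seifert, 2015) and the response to kinetic perturbations (Dechant and Sasa, 2020; Ptaszyński et al., 2024; Kwon et al., 2024). Our argument borrows this idea. Lemma A.2 is a nonlinear version of it for exit probabilities, applied to a planted potential. Liu et al. (2024) use the entropy budget of a reversible chain to prove recovery guarantees without mixing. The logarithmic transform of exit probabilities goes back to Fleming (1978).

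## 3 Problem Formulation

### 3.1 Setup and Assumptions

**Assumption 3.1.**

**[A₁]** The unit vector $v_*$ is random and independent of the noise, and $\mathbb E\,e^{\sqrt d\langle v_*,u\rangle}\le e^{\|u\|^2/2}$ for all $u\in\mathbb R^d$.

**[A₂]** $\mathbb E\,e^{\langle\mathbf U,\mathbf E\rangle}\le e^{\sigma^2\|\mathbf U\|_{\mathrm F}^2/2}$ for every tensor $\mathbf U$.

The uniform laws on $\mathbb S^{d-1}$ and on $\{\pm d^{-1/2}\}^d$ satisfy [A₁]. For standard Gaussian noise, symmetry transfers our cold-start results to every fixed $v_*$ on the sphere or cube, respectively.

We normalize the likelihood objective as

$$
H(x)=\sqrt{\tfrac dN}\sum_{t=1}^N\langle\mathbf T^{(t)},x^{\otimes k}\rangle=H_0(x)+\varepsilon z(x)^k,
\qquad z(x)=\sqrt d\,\langle v_*,x\rangle,\qquad \varepsilon^2=\frac{N\lambda^2}{d^{k-1}} .
$$

Here $H_0$ is the contribution of the noise. Up to sign and a rescaling of the sphere, this is the Hamiltonian of Ben Arous et al. (2020) with signal parameter $\sqrt{N\lambda^2/d}$. Their conjectured threshold is $\varepsilon\approx1$.

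### 3.2 The Dynamics

We consider two types of process $(X_t)$ at inverse temperature $\beta$. Each has a state space $\mathcal X$, a reference probability $\omega$, and a map $x(\cdot)$ from $\mathcal X$ to the unit ball that gives the current estimate. Through this map we regard $H$, $H_0$ and $z$ as functions on $\mathcal X$.

**(L) Langevin dynamics.** Here $\mathcal X=\mathbb S^{d-1}$, $x(s)=s$, and $\omega$ is uniform. The generator is $\frac1d\big(\Delta+\beta\langle\nabla H,\nabla\,\cdot\,\rangle\big)$.

**(M) Metropolis and Glauber chains.** Here $\mathcal X$ is any finite set, and $\omega>0$ and $x(\cdot)$ are arbitrary. Let $q$ be a symmetric, irreducible, nonnegative matrix with row sums at most $1$. The chain jumps from $s$ to $s'$ at rate

$$
q(s,s')\,\alpha\!\left(\frac{\omega(s')e^{\beta H(s')}}{\omega(s)e^{\beta H(s)}}\right),\qquad \alpha(t)=\min\{1,t\}\quad\text{or}\quad\alpha(t)=\frac t{1+t}.
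$$

The usual chains on the hypercube have $x(s)=s/\sqrt d$, uniform $\omega$, and $q=1/d$ on edges. Type (M) also allows auxiliary variables, regularizers and nonlocal proposals.

The objects $\mathcal X,\omega,x(\cdot),q$ are deterministic. The initial law $\rho_0$ may depend on the noise but not on $v_*$. In case (L) it has a smooth positive density. A *cold start* means the uniform initial law, for (L) or for the usual hypercube chains.

**Annealing.** A schedule consists of inverse temperatures $\beta_1,\dots,\beta_M\ge0$ and mean durations $\tau_1,\dots,\tau_M>0$. Stage $j$ runs at $\beta_j$ for an independent exponential time of mean $\tau_j$. Let $\zeta$ be the total duration and $\tau=\sum_j\tau_j$. With $\beta_0=0$, set $\beta=\sum_j(\beta_j-\beta_{j-1})_+$. For a constant or increasing schedule this is the final inverse temperature, and in general $\beta_j\le\beta$.

Finally, define the *entropy budget*, the *barrier level* and the *exit time*:

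$$
S=1+\mathbb E\big[\mathrm{KL}(\rho_0\|\omega)+\beta\operatorname{osc}H_0\big],\qquad
K_*=(8\beta\varepsilon)^{-\frac1{k-2}},\qquad
\mathcal T_K=\inf\{t:|z(X_t)|\ge K\}.
$$

Before time $\mathcal T_K$ the overlap with $v_*$ is below $K/\sqrt d$. For a cold start, Lemma A.3 gives $S\le1+C(k)\beta\sigma d$.

## 4 Main Result

Probabilities are taken over the signal, the noise and the dynamics.

**Theorem 4.1.** *For each $k\ge3$ there is $C=C(k)$ with the following property. Suppose Assumption 3.1 holds, consider a process of type (L) or (M), and let $C\sqrt{\log(2S)}\le K\le K_*$.*

*(a) For every annealing schedule with $\tau\le e^{K^2/25}$,*

$$
\mathbb P(\mathcal T_K>\zeta)\ \ge\ \big(1-e^{-K^2/100}\big)\exp\Big(-C\beta^2(S+M)\frac{N\lambda^2}{d^{k-1}}\Big).
$$

*(b) At a fixed inverse temperature $\beta$,*

$$
\mathbb P\big(\mathcal T_K>e^{K^2/100}\big)\ \ge\ \big(1-2e^{-K^2/100}\big)\exp\Big(-C\beta^2S\,\frac{N\lambda^2}{d^{k-1}}\Big).
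$$

The running time does not appear in the last factor. For a cold start we have $S=O(d)$. Taking $K\asymp\sqrt{\log d}$ or $K=K_*$ gives the following.

**Corollary 4.1.** *Fix $k\ge4$, $\sigma$ and $\beta\in(0,\infty)$, and let $d\ll N\lambda^2\ll d^{k-2}$. With probability $1-o(1)$, cold-started Langevin, Glauber or Metropolis dynamics has*

1. *overlap $O(\sqrt{\log d/d})$ up to any fixed polynomial time;*
2. *overlap $O\big((d/N\lambda^2)^{1/(2k-4)}\big)=o(1)$ up to time $\exp\big(c\,(d^{k-1}/N\lambda^2)^{1/(k-2)}\big)$, where $c=c(k,\beta)>0$.*

*The same bounds hold throughout an annealing run with $M=O(d)$ stages and with $\tau$ below the respective horizon.*

For $k=4$ this covers the conjectured hard phase. For $k\ge5$ we have $k-2>k/2$, so the dynamics fails on a polynomially wide range where spectral methods succeed. In particular, these annealing schedules do not reach the algorithmic threshold, which answers the question of Das and Schramm (2026a) for them. For $k\ge6$ we also have $k-2>\lceil k/2\rceil$, so the dynamics fails where the overparameterized method of Ding et al. (2025) succeeds.

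The time exponent $K_*^2$ has the same order as the free energy barrier of the noiseless problem, $\max_{z\ge0}(z^2/2-\beta\varepsilon z^k)$.

**Corollary 4.2.** *Fix $k\ge3$, $\sigma$, $\beta\in(0,\infty)$ and $\delta>0$, and consider a cold start at fixed temperature.*

1. *If $N\lambda^2\le d^{k-1-\delta}$, then $\mathbb P(\mathcal T_{K_*}>e^{K_*^2/100})\ge e^{-o(d)}$.*
2. *If $N\lambda^2\ll d^{\,k-2+1/(k-1)}$, then $\mathbb E\,\mathcal T_{K_*}\ge e^{K_*^2/200}$ for large $d$.*

*Proof.* By Theorem 4.1(b) the probability is at least $\frac12e^{-O(\varepsilon^2d)}$, which gives part 1. The hypothesis of part 2 says exactly that $\varepsilon^2d\ll K_*^2$. ∎

Thus the expected recovery time is superpolynomial for $N\lambda^2\ll d^{3/2}$ when $k=3$. When $k=4$ it is superpolynomial for $N\lambda^2\ll d^{7/3}$, beyond the algorithmic threshold $d^2$.

At high temperature we obtain the conjectured exponent.

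**Theorem 4.2.** *For $k\ge3$ there are $\beta_*,C>0$, depending on $k$ and $\sigma$, with the following property. Suppose Assumption 3.1 holds, $d\ge8$, $\beta\le\beta_*$ and $C\sqrt{\log d}\le K\le K_*$. Then cold-started Langevin dynamics satisfies*

$$
\mathbb P\big(\mathcal T_K\le e^{K^2/100}\big)\le C\beta\varepsilon\sqrt{\log d}+4e^{-K^2/100}+e^{-d}.
$$

*In particular, if $N\lambda^2\le d^{k-1-\delta}$, it is trapped for stretched-exponential time with probability $1-o(1)$.*

For Gaussian noise and $N\lambda^2=d^{k-1+\delta}$, Ben Arous et al. (2020) prove recovery in constant time at every fixed $\beta>0$, from the uniform law on the hemisphere $\{z>0\}$. So the exponent in Theorem 4.2 is sharp.

The next result shows that Theorem 4.1 is also sharp in its own generality. That theorem traps every chain with $\beta=1$ and $S=O(d\log d)$ when $N\lambda^2\ll d^{k-2}/\log d$.

**Proposition 4.1.** *Fix $k\ge3$ and $\delta\in(0,1)$. Let $N\lambda^2=d^{k-2+\delta}$, let $v_*$ be uniform on $\{\pm d^{-1/2}\}^d$, and let $H_0=0$. There is a chain of type (M), with $\beta=1$ and $S=O(d\log d)$, that reaches overlap $1-o(1)$ by time $d^3$ with probability at least $\frac12-o(1)$.*

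**Remark 4.1.** The inverse temperature may grow with $d$. For $\beta\ge1$, cold-started dynamics is trapped whenever $\beta^3N\lambda^2\ll d^{k-2}$. Also, Theorem 4.1 uses the noise only through $S$. It holds for any landscape $H_0$ independent of $v_*$ (smooth in case (L)), including the mixed spin glasses of Ben Arous et al. (2020).

## 5 Proof Sketch and Discussions

We compare the dynamics with the *null process*, which runs on $H_0$ alone. The null process is independent of $v_*$, so it needs time $e^{\Omega(K^2)}$ to reach $|z|=K$. A direct comparison by Girsanov's theorem costs relative entropy of order $\beta^2\varepsilon^2$ per unit time, and becomes useless after time $(\beta\varepsilon)^{-2}$. The proof replaces time by dissipation, in two steps.

**Step 1 (Dissipation).** Let $g_t$ be the density of the null process with respect to its Gibbs measure $\pi$. Its probability current is proportional to $\nabla g_t$. The total dissipation $\frac1d\iint|\nabla g_t|^2/g_t\,d\pi\,dt$ equals the decrease in free energy, and its mean is at most $S$ (Lemma A.1).

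**Step 2 (Comparison).** Put $a=e^{\beta\varepsilon z^k}$. After a time change, the true process is reversible for the same measure $\pi$, with conductances multiplied by $a$. Adding the drift $\frac1d(a-1)\nabla\log g_t$ restores the null current, and hence all one-time marginals of the null process. The cost of this drift is the dissipation weighted by $(a-1)^2/a$. The dissipation does not depend on $v_*$, and the weight has mean $O(\beta^2\varepsilon^2)$ at every point. The total cost is therefore $O(\beta^2\varepsilon^2S)$.

Lemma A.2 carries out the second step by integration by parts, without constructing the modified process. Exponential stage lengths absorb the time change, at a cost of $O(\beta^2\varepsilon^2)$ per stage.

Proposition 4.1 explains the remaining factor $d$. A chain that dissipates about $d$ units of entropy can make about $d$ irreversible binary choices. If each choice is biased by $\varepsilon$, the choices together reveal the signal once $\varepsilon^2d\gg1$. The construction is a Brownian computer in the sense of Bennett (1982). A proof of the full conjecture must exclude such a mechanism in the Gaussian landscape, so it must use more than reversibility, independence and the size of the noise.

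## 6 Conclusion

Reversible local search for tensor PCA, started uniformly at random, needs $N\lambda^2\gtrsim d^{k-2}$ at every fixed positive temperature. For $k\ge5$ this proves a polynomial gap to the best efficient algorithms, and at high temperature the threshold exponent of Langevin dynamics is exactly $k-1$. Three problems remain open: the last factor $d$ at low temperature, gradient flow at zero temperature, and annealing with deterministic switching times.

## References

- Bakry, D., Gentil, I., and Ledoux, M. (2014). *Analysis and Geometry of Markov Diffusion Operators.* Springer.
- Bandeira, A. S., Maillard, A., Nickl, R., and Wang, S. (2023). On free energy barriers in Gaussian priors and failure of cold start MCMC for high-dimensional unimodal distributions. arXiv:2209.02001.
- Barato, A. C., and Seifert, U. (2015). Thermodynamic uncertainty relation for biomolecular processes. *Phys. Rev. Lett.* 114.
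- Ben Arous, G., Gheissari, R., and Jagannath, A. (2020). Algorithmic thresholds for tensor PCA. *Ann. Probab.* 48, 2052–2087.
- Ben Arous, G., Gheissari, R., and Jagannath, A. (2021). Online stochastic gradient descent on non-convex losses from high-dimensional inference. *JMLR* 22.
- Bennett, C. H. (1982). The thermodynamics of computation: a review. *Int. J. Theor. Phys.* 21.
- Chen, Z., Mossel, E., and Zadik, I. (2023). Almost-linear planted cliques elude the Metropolis process. arXiv:2204.01911.
- Das, A., and Schramm, T. (2026a,b). Averaged annealed Markov chains achieve the algorithmic threshold for tensor PCA, Parts I and II. arXiv:2610.16705, arXiv:2610.38206.
- Dechant, A., and Sasa, S. (2020). Fluctuation-response inequality out of equilibrium. arXiv:1804.08250.
- Ding, S., Gu, Y., Liu, Y., and Fang, C. (2025). Near-optimal tensor PCA via normalized stochastic gradient ascent with overparameterization. arXiv:2510.14329.
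- Fleming, W. H. (1978). Exit probabilities and optimal stochastic control. *Appl. Math. Optim.* 4.
- Hopkins, S. B., Shi, J., and Steurer, D. (2015). Tensor principal component analysis via sum-of-square proofs. *COLT*.
- Hopkins, S. B., Schramm, T., Shi, J., and Steurer, D. (2016). Fast spectral algorithms from sum-of-squares proofs. *STOC*.
- Kunisky, D., Wein, A. S., and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing. *ISAAC Congress*.
- Kwon, E., Chun, H.-M., Park, H., and Lee, J. S. (2024). Fluctuation-response inequalities for kinetic and entropic perturbations. arXiv:2411.18108.
- Liu, K., Mohanty, S., Raghavendra, P., Rajaraman, A., and Wu, D. X. (2024). Locally stationary distributions. *FOCS*.
- Montanari, A., and Richard, E. (2014). A statistical model for tensor PCA. *NeurIPS*.
- Ptaszyński, K., Aslyamov, T., and Esposito, M. (2024). Dissipation bounds precision of current response to kinetic perturbations. arXiv:2406.08361.
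- Wei, S., Damian, A., and Lee, J. D. (2026). Improved high-dimensional estimation with Langevin dynamics and stochastic weight averaging. arXiv:2603.06028.
- Wu, Y., and Zhou, K. (2024). Sharp analysis of power iteration for tensor PCA. *JMLR* 25.

## A Proof of Theorem 4.1

### A.1 Preliminaries and Notations

Fix the noise, a schedule, and a level $4\le K\le K_*$.

**The null process.** Let $\pi_j\propto e^{\beta_jH_0}\omega$ be the null Gibbs measure of stage $j$. The null generator $\mathcal L_j^0$ is symmetric in $L^2(\pi_j)$, with Dirichlet form $\mathcal E_j(f,g)=-\int f\,\mathcal L^0_jg\,d\pi_j$.

Let $\rho_j$ be the law of the null process at the end of stage $j$, and let $g_j=d\rho_j/d\pi_j$. Since the stage has exponential length,

$$
(1-\tau_j\mathcal L^0_j)\,g_j=d\rho_{j-1}/d\pi_j .
$$

The function $g_j$ is positive, by the maximum principle in case (L) and by irreducibility in case (M). In case (L) it is also smooth. For every test function $f$,

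$$
\int f\,d\rho_{j-1}-\int f\,d\rho_j=\tau_j\,\mathcal E_j(f,g_j).\tag{1}
$$

Define the dissipation by $D_j=\tau_j\mathcal E_j(\log g_j,g_j)\ge0$ and $D=\sum_jD_j$. None of these objects depends on $v_*$.

**The signal.** Set

$$
\mathcal B=\{s\in\mathcal X:|z(s)|<K\},\qquad a_j=e^{\beta_j\varepsilon z^k},\qquad\chi(t)=\frac{(t-1)^2}t .
$$

The true generator $\mathcal L_j$ is symmetric with respect to $a_j\pi_j$. Since $K\le K_*$, we have $|\log a_j|\le z^2/8$ on $\mathcal B$.

Fix a state $s$, and let $G$ be an independent standard Gaussian. By [A₁], the variable $z=z(s)$ satisfies

$$
\mathbb E_*e^{3z^2/8}=\mathbb E\,e^{\sqrt{3/4}\,Gz}\le\mathbb E\,e^{3G^2/8}=2 .
$$

We also have $\chi(e^\phi)\le\phi^2e^{|\phi|}$ and $z^{2k}\le(4k)^ke^{z^2/4}$. Hence, at every fixed state,

$$
\mathbb E_*\big[\chi(a_j)\mathbf 1_{\mathcal B}\big]\le A:=2(4k)^k\beta^2\varepsilon^2,
\qquad
\mathbb E_*\big[e^{z^2/8}\mathbf 1_{|z|\ge K/2}\big]\le p:=2e^{-K^2/16}.\tag{2}
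$$

**An elementary inequality.** For $b,c>0$ and $t\in\mathbb R$, maximizing over $t$ and using $\log y\le y-1$ gives

$$
bt-c(e^t-1)\le b\log\frac bc-b+c\le\frac{(b-c)^2}{c}.\tag{3}
$$

**The survival probability.** Let $h_j(s)$ be the probability that the true process, started from $s$ at the beginning of stage $j$, stays in $\mathcal B$ until the end of stage $M$. Put $h_{M+1}=\mathbf 1_{\mathcal B}$. For a parameter $\theta\ge1$, define

$$
u_j=e^{-\theta}+(1-e^{-\theta})h_j,\qquad w_j=-\log u_j\in[0,\theta].
$$

The function $h_j$ is obtained by applying to $h_{j+1}$ the resolvent of the process killed outside $\mathcal B$. Hence $u_j-\tau_j\mathcal L_ju_j=u_{j+1}$ on $\mathcal B$. In case (L), interior elliptic regularity and backward induction show that $u_j$ is smooth in $\mathcal B$. Dividing by $u_j$, we obtain

$$
\tau_j\,e^{w_j}\mathcal L_je^{-w_j}+e^{\psi_j}-1=0\quad\text{on }\mathcal B,\qquad\text{where }\psi_j=w_j-w_{j+1}.\tag{4}
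$$

### A.2 Two Steps and the Proof

**Lemma A.1 (Dissipation).** *For every schedule, $D\le\mathrm{KL}(\rho_0\|\omega)+\beta\operatorname{osc}H_0$. If the temperature is constant, then also $D\le\mathrm{KL}(\rho_0\|\pi_1)$.*

**Lemma A.2 (Comparison).** *For every realization of the noise,*

$$
\mathbb E_*\int w_1\,d\rho_0\ \le\ 2A(M+D)+3\theta p\,(1+\tau+D).
$$

*Proof of Theorem 4.1.* We use only that $S\ge1+\mathbb ED$, which follows from Lemma A.1. By taking $C$ large, we may assume that $K$ exceeds any given constant depending on $k$, and that $2S\le e^{K^2/100}$.

(a) Put $\Lambda=2A(M+S)$ and $b=K^2/50$. For large $K$,

$$
3p(\tau+S)\le12\,e^{-K^2/16+K^2/25}\le e^{-b}\le\tfrac12 .
$$

Choose $\theta=2\Lambda+b$. Averaging Lemma A.2 over the noise gives

$$
\mathbb E\,w_1(X_0)\le\Lambda+\theta e^{-b}\le2\Lambda+be^{-b}.
$$

By Jensen's inequality,

$$
e^{-\theta}+\mathbb P(\mathcal T_K>\zeta)\ \ge\ \mathbb E\,u_1(X_0)\ \ge\ e^{-2\Lambda}(1-be^{-b}).
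$$

Therefore $\mathbb P(\mathcal T_K>\zeta)\ge e^{-2\Lambda}\big(1-(b+1)e^{-b}\big)\ge e^{-2\Lambda}(1-e^{-K^2/100})$. This proves (a).

(b) Divide the run into $M=\lceil S\rceil$ stages, each with $\beta_j=\beta$ and $\tau_j=e^{3K^2/100}$. Then $\tau\le e^{K^2/25}$, so (a) applies.

Let $T=e^{K^2/100}$. The event $\zeta\le T$ forces every stage to last at most $T$, so

$$
\mathbb P(\zeta\le T)\le(T/\tau_1)^M=e^{-MK^2/50}.
$$

Since $\beta\varepsilon\le1$, we have $2\Lambda\le8AM\le MK^2/100$ for large $K$. Hence $\mathbb P(\zeta\le T)\le e^{-K^2/100}e^{-2\Lambda}$, and

$$
\mathbb P(\mathcal T_K>T)\ge\mathbb P(\mathcal T_K>\zeta)-\mathbb P(\zeta\le T)\ge\big(1-2e^{-K^2/100}\big)e^{-2\Lambda}.
$$

Finally $2\Lambda\le12AS$, because $M\le2S$. ∎

### A.3 Proof of the First Step (Lemma A.1)

Take $f=\log g_j$ in (1). Since $\int\log g_j\,d\rho_{j-1}=\mathrm{KL}(\rho_{j-1}\|\pi_j)-\mathrm{KL}(\rho_{j-1}\|\rho_j)$, we get

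$$
D_j\le\mathrm{KL}(\rho_{j-1}\|\pi_j)-\mathrm{KL}(\rho_j\|\pi_j).
$$

At constant temperature this telescopes, which proves the second claim.

In general, put $e_j=\max H_0-\int H_0\,d\rho_j\in[0,\operatorname{osc}H_0]$. The right side equals

$$
\mathrm{KL}(\rho_{j-1}\|\omega)-\mathrm{KL}(\rho_j\|\omega)+\beta_j(e_{j-1}-e_j).
$$

The entropy terms telescope. Summation by parts gives

$$
\sum_j\beta_j(e_{j-1}-e_j)=\sum_j(\beta_j-\beta_{j-1})e_{j-1}-\beta_Me_M\le\beta\operatorname{osc}H_0.\qquad∎
$$

### A.4 Proof of the Second Step (Lemma A.2)

We first choose a cutoff $\eta$. In case (M), let $\eta=\mathbf 1_{\mathcal B}$. In case (L), let $\eta=\eta_0(z)$, where $\eta_0:\mathbb R\to[0,1]$ is smooth, equals $1$ on $[-K/2,K/2]$, has compact support in $(-K,K)$, and satisfies $|\eta_0'|\le1$.

Define $\Phi_j=\int\eta^2w_{j+1}\,d\rho_j$ for $0\le j\le M$. Then $\Phi_M=0$, and (2) gives $\mathbb E_*\int w_1\,d\rho_0\le\mathbb E_*\Phi_0+\theta p$. It therefore suffices to prove, for each $j$, that

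$$
\mathbb E_*[\Phi_{j-1}-\Phi_j]\le2A(1+D_j)+3\theta p\,(\tau_j+D_j).\tag{5}
$$

Fix $j$, and drop the index from $a,g,w,\psi,\pi,\rho,\mathcal L$. Applying (1) to $f=\eta^2w$ gives

$$
\Phi_{j-1}-\Phi_j=\int\eta^2\psi\,d\rho+\tau_j\mathcal E_j(\eta^2w,g).
$$

Now integrate (4) against $\eta^2a\,d\rho$ and subtract the result, which is zero:

$$
\Phi_{j-1}-\Phi_j=\int\eta^2\big[\psi-a(e^\psi-1)\big]d\rho+\tau_jR,
\qquad
R=\mathcal E_j(\eta^2w,g)-\int\eta^2a\,e^{w}\mathcal Le^{-w}\,d\rho .\tag{6}
$$

By (3), the first integral is at most $\int_{\mathcal B}\chi(a)\,d\rho$. Since $\rho$ does not depend on $v_*$, its $\mathbb E_*$-mean is at most $A$. It remains to bound $R$.

**Case I (Langevin dynamics).** Write $\Gamma(f,f')=\frac1d\langle\nabla f,\nabla f'\rangle$, $\Gamma(f)=\Gamma(f,f)$ and $\ell=\log g$. Then

$$
\mathcal E_j(f,g)=\int\Gamma(f,\ell)\,d\rho,\qquad D_j=\tau_j\int\Gamma(\ell)\,d\rho,\qquad e^w\mathcal Le^{-w}=-\mathcal Lw+\Gamma(w).
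$$

The operator $\mathcal L$ is symmetric for $a\pi$, and $\eta$ has compact support in $\mathcal B$. Integration by parts therefore gives

$$
-\int\eta^2g\,(\mathcal Lw)\,a\,d\pi=\int\Gamma(\eta^2g,w)\,a\,d\pi=\int a\big[\eta^2\Gamma(\ell,w)+2\eta\,\Gamma(\eta,w)\big]d\rho .
$$

Consequently,

$$
R=\int\Big[(1-a)\eta^2\Gamma(\ell,w)-2a\eta\,\Gamma(\eta,w)-a\eta^2\Gamma(w)+2\eta w\,\Gamma(\eta,\ell)\Big]d\rho .
$$

The Cauchy–Schwarz and Young inequalities, together with $0\le w\le\theta$, give

$$
\begin{aligned}
(1-a)\eta^2\Gamma(\ell,w)&\le\tfrac12a\eta^2\Gamma(w)+\tfrac12\chi(a)\eta^2\Gamma(\ell),\\
-2a\eta\,\Gamma(\eta,w)&\le\tfrac12a\eta^2\Gamma(w)+2a\,\Gamma(\eta),\\
2\eta w\,\Gamma(\eta,\ell)&\le\theta\sqrt{\Gamma(\eta)}\,\big(1+\Gamma(\ell)\big).
\end{aligned}
$$

The terms containing $\Gamma(w)$ cancel, so

$$
R\le\int\Big[\tfrac12\chi(a)\mathbf 1_{\mathcal B}\,\Gamma(\ell)+2a\,\Gamma(\eta)+\theta\sqrt{\Gamma(\eta)}\,\big(1+\Gamma(\ell)\big)\Big]d\rho .
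$$

Since $\Gamma(z)\le1$, we have $\Gamma(\eta)\le\mathbf 1_{K/2\le|z|<K}$. Neither $\ell$ nor $\rho$ depends on $v_*$, so we may apply (2) under the integral. This yields

$$
\tau_j\mathbb E_*R\le\tfrac12AD_j+2p\tau_j+\theta p(\tau_j+D_j).
$$

Together with (6), this proves (5).

**Case II (Metropolis and Glauber chains).** Let $m(t,t')=t\,\alpha(t'/t)$, which is $\min\{t,t'\}$ or $tt'/(t+t')$. This function is symmetric, nondecreasing in each argument, homogeneous of degree one, and at most $t$.

For a pair $(s,s')$ with $q(s,s')>0$, let primes denote values at $s'$. Define the null conductance $c$ and the true conductance $\kappa c$ by

$$
c=q(s,s')\,m(\pi,\pi'),\qquad\kappa c=q(s,s')\,m(a\pi,a'\pi').
$$

The true jump rate from $s$ to $s'$ is $\kappa c/(a\pi)$. By monotonicity and homogeneity, $\kappa$ lies between $a$ and $a'$. Since $\chi$ is convex and nonnegative, $\chi(\kappa)\le\chi(a)+\chi(a')$. In this notation,

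$$
R=\sum_{s\in\mathcal B}\sum_{s'}c\,\Big[w\,(g-g')-\kappa g\,(e^{w-w'}-1)\Big].
$$

*Pairs inside $\mathcal B$.* Combine the terms of $(s,s')$ and $(s',s)$. Label the pair so that $g\ge g'$, and put $t=w-w'$. Using $e^{-t}-1\ge-t$ and then (3),

$$
\begin{aligned}
(g-g')t-\kappa g(e^t-1)-\kappa g'(e^{-t}-1)
&\le(g-g'+\kappa g')\,t-\kappa g(e^t-1)\\
&\le\chi(\kappa)\frac{(g-g')^2}{g}\\
&\le\big(\chi(a)+\chi(a')\big)(g-g')\log\frac g{g'} .
\end{aligned}
$$

The sum of $c\,(g-g')\log(g/g')$ over all unordered pairs is $D_j/\tau_j$. By (2), the pairs inside $\mathcal B$ contribute at most $2AD_j$ to $\tau_j\mathbb E_*R$.

*Pairs with $s\in\mathcal B$ and $s'\notin\mathcal B$.* Using $0\le w\le\theta$ and $m(t,t')\le t$, the summand is at most

$$
c\,g\,(\theta+\kappa)\le\rho(s)\,q(s,s')\,\big(\theta+a(s)\big).
$$

For such a pair, $|z(s')|\ge K$ and $a(s)\le e^{K^2/8}\le e^{z(s')^2/8}$. Apply (2) at $s'$, and use $\sum_{s,s'}\rho(s)q(s,s')\le1$. These pairs contribute at most $(\theta+1)p\tau_j$.

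Altogether $\tau_j\mathbb E_*R\le2AD_j+2\theta p\tau_j$, and (5) follows from (6). ∎

### A.5 Proofs of Complementary Results

*Proof of Theorem 4.2.* Let $C_0$ be the constant of Lemma A.3, and choose $\beta_*$ so that $\beta_*k^2C_0\sigma\le\frac14$. The event $\mathcal G=\{\|H_0\|_\infty\le C_0\sigma d\}$ has probability at least $1-e^{-d}$. On this event,

$$
\mathrm{Ric}-\beta\nabla^2H_0\succeq(d-2-d/4)\,I\succeq(d/2)\,I .
$$

So the null generator satisfies the curvature condition $\mathrm{CD}(\frac12,\infty)$. By the Bakry–Émery theorem, under $\mathrm{CD}(r,\infty)$ with $r>0$, relative entropy to equilibrium decays at least as fast as $e^{-2rt}$ (Bakry et al., 2014, Chapter 5).

Let $\pi$ be the null Gibbs measure, and let $\nu$ be the law of the null process at time $t_0=\log d$. Initially $\mathrm{KL}(\omega\|\pi)\le\beta\operatorname{osc}H_0\le d$. Hence $\mathrm{KL}(\nu\|\pi)\le1$ on $\mathcal G$.

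Consider the hybrid process that follows the null dynamics until $t_0$ and the true dynamics afterwards. Up to time $t_0$ it is independent of $v_*$. By Girsanov's theorem and [A₁], its relative entropy with respect to the true process is

$$
\frac14\,\mathbb E\int_0^{t_0}\Gamma(\beta\varepsilon z^k)(X_t)\,dt\le\frac{k^2\beta^2\varepsilon^2}4\int_0^{t_0}\mathbb E\,z(X_t)^{2k-2}\,dt\le C\beta^2\varepsilon^2\log d .
$$

By Pinsker's inequality, the two path laws differ by at most $C\beta\varepsilon\sqrt{\log d}$ in total variation.

We now bound the exit probability of the hybrid. Theorem 4.1(b) with $\lambda=0$ shows that it leaves $\mathcal B$ by time $t_0$ with probability at most $2e^{-K^2/100}$.

For later times, fix a noise in $\mathcal G$ and restart from $\rho_0=\nu$, which does not depend on $v_*$. The second claim of Lemma A.1 gives $D\le1$, so the proof of Theorem 4.1(b) applies with $S=2$. The hybrid therefore leaves $\mathcal B$ during the next $e^{K^2/100}$ units of time with probability at most $2e^{-K^2/100}+C\beta^2\varepsilon^2$. Adding these bounds and using $\beta\varepsilon\le1$ completes the proof. ∎

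*Proof of Proposition 4.1.* Write $v_*=y/\sqrt d$, so that $z(x)=\langle y,x\rangle$ and $\varepsilon\sqrt d=d^{\delta/2}$. We work on the event $y_1=1$, which has probability $\frac12$.

*Parameters.* Define

$$
F_\pm(Z)=\varepsilon2^{-k}\big[(Z\pm1)^k-Z^k\big],\qquad
\mu(Z)=\tanh\frac{F_+(Z)-F_-(Z)}2,\qquad
Z_*=\Big(\frac{\sqrt{\log d}}\varepsilon\Big)^{\frac1{k-1}} .
$$

For large $d$ we have $Z_*\le d^{1/4}$. For $1\le Z\le3Z_*$ we have $|F_\pm(Z)|\le\frac12\log d$ and

$$
\sqrt d\,\mu(Z)\ge c\min\{\sqrt d,\ d^{\delta/2}Z\}.
$$

Also $\mu((1+o(1))Z)=(1+o(1))\mu(Z)$. This holds because $F_+-F_-$ is a polynomial with nonnegative coefficients and $\tanh$ is concave on $[0,\infty)$.

Set $Z_0=1$ and $Z_{r+1}=\min\{\sqrt d\,\mu(Z_r),\,2Z_*\}$. Let $L$ be the first index with $Z_L\ge Z_*$. Then $L=O(1/\delta)$, $Z_{r+1}\ge2Z_r$ for $r<L$, and $\mu(Z_L)=1-o(1)$.

*The chain.* The state space is a rooted tree whose vertices alternate between *hubs* and *gates*. Each non-leaf hub has two gates as children, and each gate has one hub as its child. A path from the root to a leaf passes through rounds $r=0,\dots,L$, each consisting of $d$ such forks.

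Round $r$ has a base vector $x_r$, with $x_0=e_1$. Its hubs have location $x_r/2$. The gates of its $i$-th fork have locations $(x_r+\xi_ie_i)/2$, with $\xi_i=\pm1$. The signs $\xi$ chosen in round $r<L$ determine

$$
x_{r+1}=\frac{Z_{r+1}}{\sqrt d\,\mu(Z_r)}\cdot\frac\xi{\sqrt d}.
$$

The signs of round $L$ determine the location $\xi/\sqrt d$ of the leaf. All locations lie in the unit ball.

Give a hub preceded by $n$ forks the weight $\omega\propto d^{5n}$, and give its two gates the weight $d^{5n-1}$. Take $q=\frac13$ on edges, use the Metropolis rule, and start at the root. Then $\mathrm{KL}(\rho_0\|\omega)=O(d\log d)$.

*An idealized chain.* Let a hub of round $r$ jump to its gate $\xi_i$ at rate $\frac1{3d}\exp F_{\xi_iy_i}(z(x_r))$, and never to its parent. Let a gate jump to each of its two neighbors at rate $\frac13$.

Given $y$ and the earlier rounds, the signs of round $r$ are then independent, with $\mathbb E[\xi_iy_i]=\mu(z(x_r))$. Thus $\langle y,\xi\rangle/\sqrt d$ has mean $\sqrt d\,\mu(z(x_r))$ and variance at most $1$. By Chebyshev's inequality and induction on $r$, with probability $1-o(1)$ we have $z(x_r)=(1+o(1))Z_r$ for all $r$, and the leaf has overlap $1-o(1)$.

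Each fork takes two attempts on average. While these estimates hold, each attempt takes expected time $O(d^{3/2})$. So the leaf is reached by time $d^3$ with probability $1-o(1)$.

*Coupling.* On this event $H$ is nondecreasing along successive hubs. This remains true if the last sign of a round is flipped. With respect to the weight $\omega e^H$, every visited gate is therefore lighter than both of its neighbors, and lighter than its child by a factor of at least $d^5$.

The true rates thus agree with the idealized ones, except that a hub may jump to its parent, at rate at most $d^{-5}$. Such a jump occurs before time $d^3$ with probability at most $d^{-2}$. Hence the two chains can be coupled to agree until the leaf is reached, with probability $1-o(1)$. ∎

### A.6 Auxiliary Lemma

**Lemma A.3.** *Let $\|H_0\|_\infty$ be the supremum of $|H_0|$ over the unit ball. Under [A₂] there is $C_0=C_0(k)$ such that $\mathbb E\|H_0\|_\infty\le C_0\sigma d$ and $\mathbb P(\|H_0\|_\infty>C_0\sigma d)\le e^{-d}$. Moreover, $\|\nabla^2H_0\|_{\mathrm{op}}\le k^2\|H_0\|_\infty$ on the sphere.*

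*Proof.* By homogeneity the supremum is attained on the sphere. On a great circle, $H_0$ is a trigonometric polynomial of degree at most $k$. Bernstein's inequality bounds its first and second derivatives by $k\|H_0\|_\infty$ and $k^2\|H_0\|_\infty$. The second bound is the Hessian estimate.

The first bound shows that $\|H_0\|_\infty$ is at most twice the maximum of $|H_0|$ over a net of geodesic radius $1/(2k)$. There is such a net with at most $(Ck)^d$ points. At each point, $H_0$ is sub-Gaussian with variance proxy $\sigma^2d$. A union bound and integration of the tail complete the proof. ∎
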